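\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title{Large clusters modulo one: Weyl's inequality and chords of a parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many of the first $N$ values of a real quadratic polynomial can fall, modulo one,
into an interval of length $1/N$. For a Diophantine leading coefficient, Weyl's method gives
the bound $N^{1/2+\epsilon}$. We pass this square-root barrier by a power of $N$, wherever the
interval lies: the exponent $\frac12$ becomes $\frac5{11}$ for $\alpha n^2$, and
$\frac{13}{28}$ for a general quadratic. We deduce the exact worst-case exponent among numbers
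of any given irrationality exponent $\mu\ge\frac{11}4$, and a new bound for the points of a
modular parabola in an arbitrarily placed box.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A basic question about the sequence $f(n)=\alpha n^2+\beta n$ modulo one is how tightly
its terms can bunch together. The first $N$ terms have mean spacing $1/N$, and the largest cluster
at that scale has size
\begin{equation}\label{defC}
C(N,f)=\max_{\gamma\in\mathbb R}\ \#\Big\{1\le n\le N:\ \|f(n)+\gamma\|\le \frac1N\Big\},
\end{equation}
where $\|x\|$ is the distance from $x$ to the nearest integer. If $(a,q)=1$ and
$|\alpha-a/q|\le 1/q^2$, then Weyl's differencing method \cite{We} gives
\begin{equation}\label{Weyl}
C(N,f)\ll_\epsilon N^\epsilon\Big(N^{1/2}+\frac N{\sqrt q}+\sqrt{\frac qN}\,\Big).
\end{equation}
The last two terms come from real examples: take $f(n)=n^2/q$, and consider either the integers
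$n\le\sqrt{q/N}$ or, when $q$ is a square, the multiples of $\sqrt q$. The first term is all that
the method yields for a number such as $\sqrt2$. The problem we address is to prove that
\begin{equation}\label{goal}
C(N,f)\ll N^{1/2-\eta}\qquad\text{for some }\eta>0,
\end{equation}
whenever $\alpha$ is not too well approximable by rationals.

The Poisson model of Rudnick, Sarnak and Zaharescu \cite{RSZ} suggests that the clusters of
$\sqrt2\,n^2$ have size $O(N^\epsilon)$. The pair correlation of $\alpha n^2$ was shown to be
Poissonian for almost all $\alpha$ by Rudnick and Sarnak \cite{RS} (see also Heath-Brown
\cite{HB}), and very recently for every $\alpha$ of irrationality exponent less than $3$ in
\cite{Pair}. However, a cluster of size $C$ accounts for about $C^2$ close pairs out of a total of
order $N$, so that counting pairs gives only $C\ll\sqrt N$. Averaging over $\alpha$ does better,
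but says nothing about a given number. We know of no earlier proof of \eqref{goal} for
$\sqrt2\,n^2$, or for any other polynomial with algebraic coefficients.

We prove \eqref{goal} for every $\alpha$ of irrationality exponent less than $3$, and we shall see
that it can fail when that exponent equals $3$. Two special cases will indicate the strength of the
results, and we state them first.

\begin{corollary}\label{corAlg}
Let $\alpha$ be a real algebraic irrational, or any irrational of irrationality exponent at most
$\frac{11}4$. Then, uniformly in $\gamma$,
\[
\#\Big\{1\le n\le N:\ \|\alpha n^2+\gamma\|\le\frac1N\Big\}\ll_{\alpha,\epsilon}N^{\frac5{11}+\epsilon}.
\]
\end{corollary}

The second case concerns congruences, and holds for every modulus.

\begin{corollary}\label{corMod}
Let $(a,q)=1$, let $b$ be an integer, and let $q^{14/27}\le N\le q^{14/15}$. Let $I$ be any set of
$N$ consecutive integers, and $I'$ any set of at most $q/N$ consecutive integers. The number of
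$n\in I$ for which $an^2+bn$ is congruent modulo $q$ to an element of $I'$ is
$\ll_\epsilon N^{\frac{13}{28}+\epsilon}$.
\end{corollary}

For a box of sides $q^{2/3}$ and $q^{1/3}$ this gives $q^{13/42+\epsilon}$. Here both
\eqref{Weyl} and, for prime $q$, the trivial bound of two points on each row stop at the exponent
$\frac13$. Bounds for polynomial congruences in arbitrary boxes were studied by Cilleruelo, Garaev,
Ostafe and Shparlinski \cite{CGOS}. A box of this particular shape, placed at the origin, is the
critical case in the large sieve for square moduli \cite{BZ}, and Baier \cite{Ba1,Ba2} has obtained
power savings there under unproved hypotheses. At the origin one can also exploit the homogeneity
of $n^2$, as Zaharescu \cite{Za} did in Heilbronn's problem. That resource disappears once the box
is moved, and the point of our results is that its position does not matter.

Both corollaries come from the following improvements of \eqref{Weyl}.

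\begin{theorem}\label{main1}
Let $f(n)=\alpha n^2+\beta n$, and suppose that $(a,q)=1$ and $|\alpha-a/q|\le1/q^2$. Then for all
$N\ge1$ and $\epsilon>0$,
\[
C(N,f)\ll_\epsilon N^\epsilon\Big(N^{\frac{13}{28}}+\frac N{\sqrt q}+\sqrt{\frac qN}\,\Big).
\]
\end{theorem}

If the linear term is absent, a symmetry in the argument gives a little more.

\begin{theorem}\label{main2}
Let $f(n)=\alpha n^2$, with $\alpha$, $a$ and $q$ as in Theorem \ref{main1}. Then
\[
C(N,f)\ll_\epsilon N^\epsilon\Big(N^{\frac5{11}}+\frac N{\sqrt q}+\sqrt{\frac qN}\,\Big).
\]
\end{theorem}

Bounds for clusters lead at once to bounds for bilinear forms and for higher correlations. In each
of the next two statements, \eqref{Weyl} would give $\frac12$ in place of our exponent. We write
$e(x)=e^{2\pi ix}$.

\begin{corollary}\label{corLS}
Let $f$ and $q$ be as in Theorem \ref{main1}, with $N^{15/14}\le q\le N^{27/14}$. For any complex
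numbers $a_j$,
\[
\sum_{n\le N}\Big|\sum_{j\le N}a_je(jf(n))\Big|^2\ll_\epsilon N^{1+\frac{13}{28}+\epsilon}\sum_{j\le N}|a_j|^2 .
\]
\end{corollary}

\begin{corollary}\label{corCorr}
Let $\alpha$ be as in Corollary \ref{corAlg}, and fix $m\ge3$. The number of $m$-tuples of positive
integers $n_1,\dots,n_m\le N$ with $\|\alpha n_i^2-\alpha n_1^2\|\le1/N$ for every $i$ is
$\ll_{\alpha,m,\epsilon}N^{1+\frac5{11}(m-2)+\epsilon}$.
\end{corollary}

A cluster is a set of integer points lying very close to a parabola. The classical proof of
\eqref{Weyl} says that, on average, each integer $h\le N$ is the width of few chords joining these
points. So a cluster of size near $\sqrt N$ must use up nearly all of the available widths. Our new
ingredient, Lemma \ref{key}, shows that this cannot happen. For a fixed $g$, all the chords of
width $pg$, with $p$ a small prime, satisfy a single polynomial equation. Reducing the equation
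modulo $p$ shows that, for all but boundedly many $p$, the prime must divide the rise of the chord
as well as its width. Such chords turn out to be rare.

The construction of an auxiliary polynomial by the geometry of numbers follows Coppersmith
\cite{Co}, and is close in spirit to the determinant method of Bombieri and Pila \cite{BP}. Pairs
of points with one prescribed difference are a familiar tool, for example in the work of Filaseta
and Trifonov \cite{FT}. We produce chords whose width is divisible by $p$ by counting congruent
pairs, as in Gallagher's larger sieve \cite{Ga2}.

\medskip

Rudnick, Sarnak and Zaharescu \cite{RSZ} observed that good approximations with square
denominators create large clusters. Our theorems show that, in a range which now extends below
$\mu=3$, nothing creates larger ones.

\begin{theorem}\label{sharp}
Let $\mu\ge\frac{11}4$, and let $\alpha$ be an irrational of irrationality exponent at most $\mu$.
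Then
\begin{equation}\label{sharpeq}
C(N,f)\ll_{\alpha,\mu,\epsilon}N^{1-\frac3{2\mu}+\epsilon}
\end{equation}
for $f(n)=\alpha n^2$. If $\mu\ge\frac{14}5$, then \eqref{sharpeq} holds for
$f(n)=\alpha n^2+\beta n$, uniformly in $\beta$. Conversely, for each $\mu\ge\frac{11}4$ there is an
$\alpha$ of irrationality exponent $\mu$ such that $C(N,\alpha n^2)\gg N^{1-\frac3{2\mu}}$ for
infinitely many $N$.
\end{theorem}

We have not determined the worst-case exponent for $\mu<\frac{11}4$, and for $\sqrt2$ we remain far
from the expected bound $N^\epsilon$. Our method gives upper bounds only, and it says nothing about
the gaps in the sequence.

\section{Small fractional parts of multiples of $\alpha$}\label{prelim}

\noindent This section collects the counting estimates that we need. From here until the end of
Section \ref{chords} we assume that $(a,q)=1$, that $|\alpha-a/q|\le1/q^2$, and that $N$ is large.
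Implied constants depend only on $\epsilon$, whose value may change from line to line. Put
\[
W=\frac{N^2}q+\frac qN .
\]
Since $\|wa/q\|\ge 1/q$ when $q\nmid w$, we have
\begin{equation}\label{sep}
\|w\alpha\|\ge\frac1{2q}\qquad\text{for }1\le|w|\le \frac q2 .
\end{equation}
It follows that, for $X,\Delta>0$,
\begin{equation}\label{Bohr}
\#\{1\le w\le X:\ \|w\alpha\|\le\Delta\}\ll X\Delta+\frac Xq+q\Delta .
\end{equation}
Indeed, splitting into blocks of $\lfloor q/2\rfloor+1$ consecutive integers gives the bound
$(2X/q+1)(4q\Delta+1)$. The term $1$ in the expanded product may be dropped, because by
\eqref{sep} the set is empty unless $X>q/2$ or $\Delta\ge1/(2q)$.

For an integer $1\le h\le N$ define
\[
R(h)=\#\Big\{1\le y\le N:\ \|2\alpha hy\|\le\frac4N\Big\}.
\]

\begin{lemma}\label{line}
If $R(h)\ge17$, then there is a positive integer $y_0$ such that the integers counted by $R(h)$ are
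$y_0,2y_0,\dots,R(h)y_0$. Moreover $\|2\alpha hy_0\|\le4/(R(h)N)$.
\end{lemma}

\begin{proof}
The parallelogram $|y|\le N$, $|z-2\alpha hy|\le4/N$ has area $16$ and contains $2R(h)+1\ge35$
integer points. If these were not collinear, their convex hull would have area at least $33/2$ by
Pick's theorem. So they lie on a line through the origin. By convexity and symmetry they are the
points $t(y_0,z_0)$ with $|t|\le R(h)$, and taking $t=R(h)$ gives the last assertion.
\end{proof}

\begin{lemma}\label{tail}
For $T\ge17$ we have
\begin{equation}\label{tail1}
\sum_{\substack{h\le N\\ R(h)\ge T}}R(h)\ll N^\epsilon\Big(\frac NT+W\Big).
\end{equation}
For any set $\mathcal H$ of integers in $[1,N]$ we have
\begin{equation}\label{tail2}
\sum_{h\in\mathcal H}(R(h)+1)\ll N^\epsilon\big(\sqrt{|\mathcal H|N}+W\big).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $T\le R(h)<2T$. By Lemma \ref{line}, $h$ divides the integer $w=2hy_0$, which
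satisfies $w\le2N^2/T$ and $\|w\alpha\|\le4/(TN)$. By \eqref{Bohr} and the divisor bound, there are
$\ll N^\epsilon(N/T^2+W/T)$ such $h$. Multiply by $2T$ and sum over dyadic ranges to obtain
\eqref{tail1}. For non-empty $\mathcal H$, the left side of \eqref{tail2} is
$\ll T|\mathcal H|+N^\epsilon(N/T+W)$, and we choose $T=17\sqrt{N/|\mathcal H|}$.
\end{proof}

We shall have to discard the widths that are related to small values of $\|c\alpha y^2\|$. Given
$J$, let $\mathcal Y$ be the set of positive integers $y$ for which there is an integer $c$ with
\begin{equation}\label{defY}
1\le c\le J^3,\qquad cy^2\le JN^2,\qquad \|c\alpha y^2\|\le\frac{2J}N .
\end{equation}
Let $\mathcal E$ be the set of integers $ty\le N$ with $1\le t\le J$ and $y\in\mathcal Y$.

\begin{lemma}\label{exc}
If $N\le q\le N^2$ and $17\le J\le N^{1/11}$, then
\[
\sum_{h\in\mathcal E}(R(h)+1)\ll N^\epsilon\Big(\frac NJ+W\Big).
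\]
\end{lemma}

\begin{proof}
For each $c$, let $Y_c$ be the number of $y$ satisfying \eqref{defY}. Two such values $y>y'$ give a
positive integer $w=c(y-y')(y+y')\le JN^2$ with $\|w\alpha\|\le4J/N$. Each $w$ arises from
$\ll N^\epsilon$ triples $(c,y,y')$. Since $W\le2N$, \eqref{Bohr} gives
\[
\sum_{c\le J^3}Y_c(Y_c-1)\ll N^\epsilon(J^2N+JW)\ll J^2N^{1+\epsilon}.
\]
By Cauchy--Schwarz,
\[
|\mathcal Y|\le J^3+\sum_{c\le J^3}\max(Y_c-1,0)\ll J^{5/2}N^{1/2+\epsilon},
\]
and so $|\mathcal E|\ll J^{7/2}N^{1/2+\epsilon}$. Now \eqref{tail2} bounds our sum by
$N^\epsilon(J^{7/4}N^{3/4}+W)$. Finally $J^{7/4}N^{3/4}\le N/J$, because $J^{11}\le N$.
\end{proof}

\section{Large clusters and chords with a common factor}\label{chords}

\noindent Fix $\beta$ and $\gamma$, and let
\[
\mathcal A=\Big\{1\le n\le N:\ \|\alpha n^2+\beta n+\gamma\|\le\frac1N\Big\}.
\]
For $n\in\mathcal A$, let $m(n)$ be the integer nearest to $\alpha n^2+\beta n+\gamma$. A
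\emph{chord} is a pair $n<n'$ of elements of $\mathcal A$. We attach to it the four integers
\[
h=n'-n,\qquad s=n'+n,\qquad k=m(n')-m(n),\qquad \ell=2m(n')+2m(n),
\]
and we call $h$ its \emph{width} and $k$ its \emph{rise}. The chord is determined by $h$ and $s$.
Since $2n^2+2n'^2=s^2+h^2$, we have
\begin{align}
k&=h(\alpha s+\beta)+u, & |u|&\le 2/N,\label{keq}\\
\ell&=\alpha(s^2+h^2)+2\beta s+4\gamma+v, & |v|&\le 4/N.\label{leq}
\end{align}
Let $r(h)$ be the number of chords of width $h$. If two of them have left endpoints $n$ and $n+y$,
then \eqref{keq} shows that $\|2\alpha hy\|\le4/N$. Therefore
\begin{equation}\label{rR}
r(h)\le R(h)+1 .
\end{equation}

For the rest of this section we suppose that $N\le q\le N^2$, and we put
\begin{equation}\label{defJ}
J=\begin{cases}\frac1{40}N^{1/14}&\text{if }\beta\ne0,\\[3pt]
\frac1{40}N^{1/11}&\text{if }\beta=0.\end{cases}
\end{equation}
Let $\mathcal P$ be the set of primes in $(J/2,J]$. As $N$ is large, Lemma \ref{exc} applies with
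this $J$, and every $p\in\mathcal P$ exceeds $N^{1/15}$. In particular, a non-zero integer of
absolute value at most $N^2$ is divisible by fewer than $30$ primes of $\mathcal P$.

\begin{lemma}\label{key}
Let $g$ be a positive integer. There are fewer than $30$ primes $p\in\mathcal P$ for which some
chord has width $pg$ and rise not divisible by $p$.
\end{lemma}

\begin{proof}
For integers $c_1,\dots,c_8$ consider the polynomial
\[
F(P,S,K,L)=c_1K^2+c_2PSK+c_3PK+P^2\big(c_4L+c_5S^2+c_6S+c_7+c_8P^2\big).
\]
In view of \eqref{keq} and \eqref{leq} we substitute
\[
K=gP(\alpha S+\beta)+U,\qquad L=\alpha(S^2+g^2P^2)+2\beta S+4\gamma+V .
\]
This preserves the shape of $F$, which becomes
\begin{equation}\label{newF}
d_1U^2+d_2PSU+d_3PU+P^2\big(d_4V+d_5S^2+d_6S+d_7+d_8P^2\big),
\end{equation}
where
\begin{align*}
d_1&=c_1, & d_5&=c_5+\alpha c_4+g\alpha c_2+g^2\alpha^2c_1,\\
d_2&=c_2+2g\alpha c_1, & d_6&=c_6+2\beta c_4+g\alpha c_3+g\beta c_2+2g^2\alpha\beta c_1,\\
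d_3&=c_3+2g\beta c_1, & d_7&=c_7+4\gamma c_4+g\beta c_3+g^2\beta^2c_1,\\
d_4&=c_4, & d_8&=c_8+\alpha g^2c_4 .
\end{align*}
These linear forms in $c_1,\dots,c_8$ make up a triangular system of determinant $1$.

Take any chord of width $pg$ with $p\in\mathcal P$. At $(P,S,U,V)=(p,s,u,v)$, the eight monomials
in \eqref{newF} are at most $4b_1,\dots,4b_8$ in absolute value, where
\[
(b_1,\dots,b_8)=\Big(\frac1{N^2},\ J,\ \frac JN,\ \frac{J^2}N,\ J^2N^2,\ J^2N,\ J^2,\ J^4\Big).
\]
We claim that there are integers $c_1,\dots,c_8$, not all zero, such that
\begin{equation}\label{small}
|d_i|\le\frac1{40b_i}\qquad(1\le i\le8).
\end{equation}
If $\beta\ne0$, then $b_1\cdots b_8=J^{14}/N=40^{-14}$. The product of the bounds in \eqref{small}
therefore exceeds $1$, and the claim follows from Minkowski's theorem on linear forms. If
$\beta=0$, we set $c_3=c_6=0$, which makes $d_3=d_6=0$. The other six forms have determinant $1$,
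and the product of the corresponding $b_i$ is $J^{11}/N=40^{-11}$, so that Minkowski's theorem
applies again.

With this choice $|F(p,s,k,\ell)|\le32/40$. Since it is an integer,
\begin{equation}\label{vanish}
F(p,s,k,\ell)=0
\end{equation}
for every $p\in\mathcal P$ and every chord of width $pg$.

Suppose now that at least $30$ primes $p\in\mathcal P$ have a chord of width $pg$ with $p\nmid k$.
For each of them, \eqref{vanish} gives $p\mid c_1k^2$, and hence $p\mid c_1$. As
$|c_1|=|d_1|\le N^2$, we must have $c_1=0$. Then $|c_2|=|d_2|<1$, so that $c_2=0$. Dividing
\eqref{vanish} by $p$, we now find that $p\mid c_3k$ for each of our primes. As
$|c_3|=|d_3|\le N$, it follows that $c_3=0$.

If $c_4=0$ as well, then $|c_i|=|d_i|<1$ for $5\le i\le8$, and all the $c_i$ vanish. So $c_4\ne0$,
and \eqref{small} gives
\[
1\le|c_4|\le\frac N{40J^2}\le\frac q2,\qquad
\|c_4\alpha\|\le|d_5|\le\frac1{40J^2N^2}<\frac1{2q}.
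\]
This contradicts \eqref{sep}.
\end{proof}

Lemma \ref{key} counts widths rather than chords, so we must next control the widths that occur
many times. Call $h$ \emph{exceptional} if $h\in\mathcal E$ or $r(h)\ge18$.

\begin{lemma}\label{popular}
The number of chords of exceptional width is $\ll N^\epsilon(N/J+W)$.
\end{lemma}

\begin{proof}
By \eqref{rR}, the widths in $\mathcal E$ are covered by Lemma \ref{exc}, and those with $R(h)\ge J$
are covered by \eqref{tail1}. There remains the set $\mathcal H$ of $h$ with $r(h)\ge18$ and
$R(h)<J$.

For $h\in\mathcal H$ we have $R(h)\ge17$, so let $y_0$ be as in Lemma \ref{line}. The left
endpoints of three chords of width $h$ are elements $n$, $n+t_1y_0$ and $n+t_2y_0$ of $\mathcal A$,
with $0<t_1<t_2\le R(h)$. Writing $\phi(x)=\alpha x^2+\beta x+\gamma$, we have
\[
(t_2-t_1)\phi(n)-t_2\phi(n+t_1y_0)+t_1\phi(n+t_2y_0)=c\alpha y_0^2,
\qquad c=t_1t_2(t_2-t_1).
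\]
Hence $\|c\alpha y_0^2\|\le2t_2/N\le2J/N$. Also $c\le J^3$, and $cy_0^2\le JN^2$ because
$t_2y_0\le N$. Thus $y_0\in\mathcal Y$, and every integer counted by $R(h)$ lies in $\mathcal E$.
The condition $\|2\alpha hy\|\le4/N$ is symmetric in $h$ and $y$, and so
\[
\sum_{h\in\mathcal H}r(h)\le2\sum_{h\in\mathcal H}R(h)\le2\sum_{y\in\mathcal E}R(y).
\]
Lemma \ref{exc} completes the proof.
\end{proof}

It remains to treat the chords that escape Lemma \ref{key}.

\begin{lemma}\label{divisible}
The number of pairs consisting of a chord and a prime $p\in\mathcal P$, with $p\mid h$, $p\mid k$
and $h\notin\mathcal E$, is $\ll N^\epsilon(N/J+W)$.
\end{lemma}

\begin{proof}
Write $h=pg$. The pair is determined by $(g,s,p)$, and we first show that it is determined by
$(g,s)$. If two pairs share $g$ and $s$ and have primes $p>p'$, then subtracting the two instances
of \eqref{leq} gives
\[
\|(p^2-p'^2)\alpha g^2\|\le 8/N .
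\]
So \eqref{defY} holds with $y=g$ and $c=p^2-p'^2$. But then $pg\in\mathcal E$, which we have
excluded.

Since $p\mid k$, we may divide \eqref{keq} by $p$ to obtain
\[
\|g(\alpha s+\beta)\|\le\frac1N,\qquad 1\le g\le\frac{2N}J,\qquad 1\le s\le2N .
\]
For each $g$ set aside the least solution $s_0$, if there is one. This accounts for at most $2N/J$
solutions. Every other solution has $s=s_0+y$ with $1\le y\le2N$, and the integer $w=gy$ satisfies
$w\le4N^2/J$ and $\|w\alpha\|\le2/N$. By \eqref{Bohr} and the divisor bound there are
$\ll N^\epsilon(N/J+W)$ such pairs $(g,y)$.
\end{proof}

The three lemmas together give the estimate on which our theorems rest.

\begin{proposition}\label{prop}
If $N\le q\le N^2$ and $J$ is given by \eqref{defJ}, then
\[
\sum_{p\in\mathcal P}\ \sum_{\substack{h\le N\\ p\mid h}}r(h)\ll N^\epsilon\Big(\frac NJ+W\Big).
\]
\end{proposition}

\begin{proof}
The left side counts the pairs consisting of a chord and a prime $p\in\mathcal P$ dividing its
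width. Each width has fewer than $30$ such prime factors, so Lemma \ref{popular} handles the
exceptional widths. Of the other pairs, Lemma \ref{divisible} handles those with $p\mid k$. In each
remaining pair we have $h=pg$, $p\nmid k$ and $r(h)\le17$. There are at most $2N/J$ choices for
$g$, then fewer than $30$ choices for $p$ by Lemma \ref{key}, and then at most $17$ choices for the
chord.
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2} and the Corollaries}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
We may assume that $N$ is large. Fix $\gamma$, and let $\mathcal A$ be as in Section \ref{chords}.
If $q<N$ or $q>N^2$, then $W\ge N$. In that case \eqref{rR} and \eqref{tail2} give
\[
\binom{|\mathcal A|}2=\sum_{h\le N}r(h)\ll N^\epsilon(N+W)\ll N^\epsilon W,
\]
which is enough.

Suppose then that $N\le q\le N^2$. We may assume that $|\mathcal A|\ge2J$, since otherwise there is
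nothing to prove. Let $p\in\mathcal P$, and let $\nu_p(j)$ be the number of elements of
$\mathcal A$ congruent to $j$ modulo $p$. By Cauchy--Schwarz,
\[
\sum_{\substack{h\le N\\p\mid h}}r(h)=\sum_{j=1}^p\binom{\nu_p(j)}2
\ge\frac12\Big(\frac{|\mathcal A|^2}p-|\mathcal A|\Big)\ge\frac{|\mathcal A|^2}{4p}.
\]
Since $\sum_{p\in\mathcal P}1/p\gg1/\log N$, Proposition \ref{prop} yields
\[
|\mathcal A|^2\ll N^\epsilon\Big(\frac NJ+\frac{N^2}q+\frac qN\Big).
\]
We have $N/J\ll N^{13/14}$ in all cases, and $N/J\ll N^{10/11}$ if $\beta=0$. Both theorems follow
on taking square roots.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corAlg}]
Suppose that $\alpha$ has irrationality exponent at most $\mu$, and put $Q=N^{3-3/\mu}$. Dirichlet's
theorem supplies coprime $a$ and $q\le Q$ with $|q\alpha-a|\le1/Q$, so that
$|\alpha-a/q|\le1/q^2$. Since $|q\alpha-a|\gg_{\alpha,\epsilon}q^{1-\mu-\epsilon}$, we have
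\begin{equation}\label{qrange}
N^{\frac3\mu-\epsilon}\ll q\le N^{3-\frac3\mu},
\qquad\text{and hence}\qquad
\frac N{\sqrt q}+\sqrt{\frac qN}\ll N^{1-\frac3{2\mu}+\epsilon}.
\end{equation}
Take $\mu=\frac{11}4$ and apply Theorem \ref{main2}. Algebraic irrationals have irrationality
exponent $2$, by Roth's theorem.
\end{proof}

Note that \eqref{qrange} and Theorem \ref{main1} also give \eqref{goal} for every $\alpha$ of
irrationality exponent less than $3$, uniformly in $\beta$.

\begin{proof}[Proof of Corollary \ref{corMod}]
Write $I=\{n_0+1,\dots,n_0+N\}$ and $f(n)=(an^2+(2an_0+b)n)/q$. If $n_0+n$ is counted, then $f(n)$
lies modulo one in a fixed arc of length at most $1/N$. So the count is at most $C(N,f)$. We apply
Theorem \ref{main1} with $\alpha=a/q$, noting that $N^{15/14}\le q\le N^{27/14}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLS}]
We use Gallagher's approach to the large sieve \cite{Ga1}. With $G(x)=|\sum_{j\le N}a_je(jx)|^2$ we
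have
\[
G(x)\le\int_{x-1/N}^{x+1/N}\Big(\frac N2\,G(t)+|G'(t)|\Big)\,dt .
\]
Sum this over the points $x=f(n)$. Each $t$ modulo one lies in at most $C(N,f)$ of the intervals of
integration. Moreover $\int_0^1(NG+|G'|)\ll N\sum|a_j|^2$, by Parseval and Cauchy--Schwarz. The
result now follows from Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCorr}]
By \eqref{qrange} with $\mu=\frac{11}4$, we may choose $q$ so that $W\ll N$. The argument for
\eqref{rR} shows that there are at most $R(h)+1$ admissible pairs $(n_1,n_2)$ with $n_2-n_1=h>0$.
By \eqref{tail2} there are thus $\ll N^{1+\epsilon}$ choices for $(n_1,n_2)$. Each further $n_i$ can
be chosen in $\ll N^{5/11+\epsilon}$ ways, by Corollary \ref{corAlg}.
\end{proof}

\section{Producing large clusters: Proof of Theorem \ref{sharp}}

\noindent We have $1-\frac3{2\mu}\ge\frac5{11}$ for $\mu\ge\frac{11}4$, and
$1-\frac3{2\mu}\ge\frac{13}{28}$ for $\mu\ge\frac{14}5$. So the upper bounds in Theorem \ref{sharp}
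follow from \eqref{qrange}, together with Theorems \ref{main2} and \ref{main1} respectively.

For the converse we use a lacunary series of a standard kind (compare \cite{LSV}). In this section
the implied constants may depend on $\mu$. Put
\[
q_j=4^{\lfloor\mu^j\rfloor},\qquad \alpha=\sum_{j\ge1}\frac1{q_j}.
\]
Then $q_{j+1}\asymp q_j^{\mu}$, and the $j$-th partial sum is a reduced fraction $a_j/q_j$ with
\begin{equation}\label{lac}
\frac1{q_{j+1}}<\alpha-\frac{a_j}{q_j}<\frac2{q_{j+1}} .
\end{equation}
So the irrationality exponent of $\alpha$ is at least $\mu$.

To see that it is no larger, let $b/r$ be a reduced fraction with $r$ large, and let $j$ be least
such that $q_{j+1}\ge4rq_j$. Then $q_{j-1}^{\mu-1}\ll r$, and hence $q_j\ll r^{\mu/(\mu-1)}$. If
$b/r=a_j/q_j$, then $|\alpha-b/r|\gg r^{-\mu}$ by \eqref{lac}. Otherwise
\[
\Big|\alpha-\frac br\Big|\ge\frac1{rq_j}-\frac2{q_{j+1}}\ge\frac1{2rq_j}
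\gg r^{-1-\frac\mu{\mu-1}}\ge r^{-\mu},
\]
where the last step holds because $\mu^2-3\mu+1\ge0$ for $\mu\ge\frac{11}4$.

Finally take $N=\lfloor q_j^{\mu/3}\rfloor$, and let $\lambda>0$ be a small constant depending on
$\mu$. Each $q_j$ is a square. For $1\le t\le\lambda N/\sqrt{q_j}$, the integer $n=t\sqrt{q_j}$ is at
most $N$, and \eqref{lac} gives
\[
\|\alpha n^2\|\le\frac{2n^2}{q_{j+1}}\ll\frac{\lambda^2N^2}{q_j^{\mu}}\le\frac{\lambda^2}N .
\]
Thus $\|\alpha n^2\|\le1/N$ if $\lambda$ is small enough. For all large $j$ we conclude that
$C(N,\alpha n^2)\gg N/\sqrt{q_j}\gg N^{1-\frac3{2\mu}}$, which proves Theorem \ref{sharp}.

\end{document}
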